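\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{alphaproposition}[alphatheorem]{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sbar}{\bar\sigma}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Nonorientable free boundary minimal surfaces]{Nonorientable free boundary minimal surfaces of arbitrary topology in the four-dimensional ball}
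\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact connected nonorientable surface with boundary embeds in the unit ball of $\R^4$ as a free boundary minimal surface of area less than $2\pi$. The dimension is optimal. Together with the orientable case, due to Karpukhin, Kusner, McGrath and Stern, this solves the realization problem for embedded free boundary minimal surfaces in Euclidean balls of every dimension. We also show that the number of noncongruent embeddings grows at least exponentially with the number of cross-caps. The surfaces maximize the first Steklov eigenvalue among the metrics that are invariant under an action of the Klein four-group with polygonal quotient.
\end{abstract}

\maketitle

\section*{Basic notation}

Unless stated otherwise, surfaces are compact and connected and have nonempty boundary. We use the following symbols.
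\begin{itemize}
\item $B^n$ is the closed unit ball of $\R^n$, and $D$ is the closed unit disc of $\mathbb C$.
\item $N_{c,b}$ is the nonorientable surface with $c\ge1$ cross-caps and $b\ge1$ boundary components. Its Euler characteristic is $2-c-b$.
\item $\eta$ and $\tau$ are the outward unit conormal and a unit tangent vector along the boundary of a Riemannian surface $(M,g)$.
\item $\sigma_1(M,g)$ is the first nonzero eigenvalue of the Steklov problem $\Delta u=0$ in $M$, $\partial_\eta u=\sigma u$ on $\partial M$. Its product with the length of $\partial M$ is $\sbar(M,g)$.
\end{itemize}

\section{Context and results}

A properly embedded surface in $B^n$ is a \emph{free boundary minimal surface} if its mean curvature vanishes and it is orthogonal to $\partial B^n$. The \emph{realization problem} asks which topological types occur. It is the counterpart of the question that Lawson answered for closed surfaces in $S^3$ \cite{Law70}, and it was raised for $B^3$ by Fraser and Li \cite{FL14}.

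\subsection{The realization problem}

Three methods have produced examples in $B^3$. Fraser and Schoen \cite{FS11,FS16} related free boundary minimal surfaces to the metrics that maximize $\sbar$. Gluing constructions such as \cite{FPZ17,KL21} give families of high topological complexity. Equivariant min-max theory gives, among others, the surfaces of Carlotto, Franz and Schulz \cite{CFS22}, which have connected boundary and any genus; we refer to the thesis \cite{Fra22} for this approach and for the state of the problem in 2022. Finally, Karpukhin, Kusner, McGrath and Stern \cite{KKMS24} maximized $\sbar$ under reflection groups and proved that every orientable surface is realized in $B^3$, with area less than $2\pi$.

A properly embedded surface in $B^3$ is two-sided, hence orientable. For the surfaces $N_{c,b}$, the first ball in which the question makes sense is therefore $B^4$. There, Fraser and Schoen \cite{FS16} discovered the critical M\"obius band (see also \cite{FSa21}). To our knowledge, it is the only embedded nonorientable example in $B^4$ in the literature. Maximizing $\sbar$ without symmetry, as proposed in \cite{MP20}, does not address the question: a maximizer is only known to give a branched immersion, in a ball whose dimension may grow with the topology. For closed surfaces, embedded nonorientable minimal examples in $S^4$ were recently constructed in \cite{KKMS26} by equivariant optimization of the first Laplace eigenvalue.

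\subsection{Main results}

We realize all nonorientable types in the lowest possible dimension.

\begin{alphatheorem}\label{thm:A}
For all $c,b\ge1$ there is an embedded free boundary minimal surface $\Sigma_{c,b}\subset B^4$ that is diffeomorphic to $N_{c,b}$ and has area less than $2\pi$. Its four coordinate functions form a basis of its first Steklov eigenspace.
\end{alphatheorem}

Combined with \cite{KKMS24}, this shows that topology is the only obstruction.

\begin{corollary*}
Let $n\ge3$. A surface embeds in $B^n$ as a free boundary minimal surface if and only if it admits a smooth proper embedding in $B^n$.
\end{corollary*}

In $B^3$, the lower bound of \cite{KKMS24} on the number of examples with given topology is linear in the genus. In our setting we obtain an exponential bound.

\begin{alphatheorem}\label{thm:B}
There is a universal constant $\delta>0$ such that, for all $c,b\ge1$, at least $\delta\,2^c$ pairwise noncongruent surfaces satisfy the conclusions of Theorem~\ref{thm:A}.
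\end{alphatheorem}

The surface $\Sigma_{1,1}$ is the critical M\"obius band, by the uniqueness theorem in \cite{FS16}. The areas of the other surfaces behave as follows.

\begin{alphaproposition}\label{prop:C}
The area of the surface $\Sigma_{c,b}$ constructed below is strictly increasing in $c$ and in $b$, and it converges to $2\pi$ as $c+b\to\infty$.
\end{alphaproposition}

\subsection{Structure of the paper}

Each of our surfaces consists of four congruent minimal polygons. A side of the polygon lies either on $\partial B^4$ or on one of three $2$-planes that share a line. The order in which these sides occur is recorded by a cyclic word, and the word determines the topology (Section~\ref{sec:setting}).

For a suitable class of words we show that $\sbar<4\pi$ and that $\sigma_1$ has multiplicity at most four (Section~\ref{sec:spectrum}). Hence a maximizing metric gives an embedded surface in $B^4$ (Section~\ref{sec:eigenmaps}). It remains to prove that a maximizer exists. In Section~\ref{sec:degeneration} we show that a maximizing sequence can degenerate only by losing letters of the word. In Section~\ref{sec:surgery} we show that restoring a letter, which adds a hole, handles, strips or a cross-cap to the surface, strictly increases $\sbar$. The main results are then proved in Sections~\ref{sec:proofs} and~\ref{sec:asymptotic}.

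The closest earlier works are \cite{KKMS24} and \cite{KKMS26}. We owe to \cite{KKMS24} the general scheme: symmetry is used to bound both the eigenvalue and its multiplicity, and strict inequalities are tied to the separation of points by eigenfunctions. Strict inequalities for handles and cross-caps on closed surfaces are due to Petrides \cite{Pet24} and to Karpukhin, Petrides and Stern \cite{KPS25}, and the idea of opening a small hole appears in \cite{FS16}. Here we obtain all the strict inequalities from one direct construction. The only recent result that we use without proof is the existence of a maximizer in a fixed conformal class, Theorem~\ref{thm:conformal}.

\section{Setting and definitions}\label{sec:setting}

In this section we introduce the surfaces and the variational problem.

\subsection{Words and polygons}

Let $(x_0,x_1,x_2,x_3)$ be the coordinates of $\R^4$. For $i=1,2,3$, let $\rho_i$ be the linear map that preserves $x_0$ and $x_i$ and changes the sign of the other two coordinates. Then $\rho_1\rho_2=\rho_3$, and $G=\{\mathrm{id},\rho_1,\rho_2,\rho_3\}$ is a Klein four-group. Its four characters $s_0,\dots,s_3$ are given by $x_i\circ\gamma=s_i(\gamma)x_i$. A function $u$ on a space with a $G$-action has \emph{parity} $i$ if $u\circ\gamma=s_i(\gamma)u$ for all $\gamma\in G$.

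\begin{definition}
A \emph{word} is a finite cyclic sequence of letters in $\{0,1,2,3\}$ in which consecutive letters differ, the letter $0$ occurs, and at least two of the \emph{colors} $1,2,3$ occur. For words $v$ and $w$, we write $v\preceq w$ if $v$ is obtained from $w$ by deleting some letters, possibly none. A word is \emph{admissible} if it can be cut into two blocks of consecutive letters, the first containing only the letters $0$ and $3$, the second not containing $0$.
\end{definition}

If $w$ is admissible and $v\preceq w$, then $v$ is admissible.

\begin{definition}
A \emph{polygon} $P$ of type $w$ is the disc $D$ with a subdivision of $\partial D$ into nondegenerate closed arcs, the \emph{sides}, labelled in order by the letters of $w$. A side is \emph{free} if its label is $0$, and it is a \emph{mirror} otherwise. We set
\[
M_P=(D\times G)/\sim,\qquad (z,\gamma)\sim(z,\gamma\rho_i)\ \text{ whenever $z$ lies on a mirror of color $i$.}
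\]
If $w$ is admissible, we denote by $J$ and $I$ the arcs of $\partial D$ that correspond to its first and second block. Thus $J$ contains all free sides, and $I$ contains all mirrors of colors $1$ and $2$.
\end{definition}

This is the small cover construction of \cite{DJ91}, with some sides left unglued. The group $G$ acts on $M_P$, and we identify $D$ both with $D\times\{\mathrm{id}\}$ and with $M_P/G$. The stabilizer of $p\in D$ is generated by those $\rho_i$ for which $p$ lies on a mirror of color $i$. Any two of the $\rho_i$ generate $G$, so $M_P$ is connected.

Given $p\in\partial D$, choose a conformal coordinate $\zeta$ centered at $p$ in which $D$ is a quadrant if $p$ is a vertex, and a half-plane otherwise. Extend $\zeta$ by reflection across the mirrors. We call this a \emph{standard chart}. Its image is a half-disc if $p$ lies on a free side, and a disc otherwise. These charts make $M_P$ a smooth surface with a $G$-invariant conformal structure. The boundary $\partial M_P$ is the preimage of the free sides, and none of its points is fixed by all of $G$.

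\begin{lemma}\label{lem:topology}
Let $P$ have $n$ sides. Then $\chi(M_P)=4-n$, and $M_P$ is nonorientable if and only if all three colors occur. A free side gives two boundary components of $M_P$ if its two neighbors have the same color, and one otherwise.
\end{lemma}

\begin{proof}
If there are $f$ free sides, then $M_P$ has $4$ faces, $2n+2f$ edges and $n+2f$ vertices. This gives $\chi(M_P)$.

If $M_P$ is oriented and the color $i$ occurs, then $\rho_i$ reverses the orientation. This cannot happen for all three colors, because $\rho_1\rho_2=\rho_3$. If the color $k$ is missing, we orient $D\times\{\gamma\}$ according to the sign $s_k(\gamma)$.

Finally, the components lying over a free side with neighbors of colors $i$ and $j$ correspond to the cosets of $\langle\rho_i,\rho_j\rangle$ in $G$.
\end{proof}

\begin{remark}\label{rem:uniformization}
By uniformization, we may regard as a polygon any Riemannian disc with piecewise smooth boundary, right-angled corners and labelled sides. In particular, let $g$ be any smooth $G$-invariant metric on $M_P$. Uniformizing $(D,g)$ and reflecting, we see that $(M_P,g)$ is equivariantly conformal to $M_{P'}$ for a polygon $P'$ of the same type.
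\end{remark}

\subsection{The variational problem}

For a word $w$ we define
\[
\Lambda(w)=\sup\{\sbar(M_P,g) : P\text{ is of type }w,\ g\text{ is a smooth $G$-invariant metric on }M_P\}.
\]
By Remark~\ref{rem:uniformization}, we may assume that $g$ lies in the conformal class of $M_P$ whenever this is convenient. All our results will be deduced from the following statement.

\begin{theorem}\label{thm:main}
Let $w$ be an admissible word. Then $\Lambda(w)<4\pi$, and $\Lambda(v)<\Lambda(w)$ for every word $v\preceq w$ other than $w$. Moreover, there are a polygon $P$ of type $w$ and a $G$-equivariant free boundary minimal embedding $\Phi\colon M_P\to B^4$ of area $\Lambda(w)/2$, whose nonzero components are first Steklov eigenfunctions.
\end{theorem}

It is useful to allow rough boundary measures. Let $\mu\neq0$ be a finite $G$-invariant measure on $\partial M_P$, and let $\Var_\mu$ denote the variance with respect to $\mu/\mu(\partial M_P)$. We define $\sbar(P,\mu)$ as the largest constant such that
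\[
\sbar(P,\mu)\Var_\mu(u)\le\int_{M_P}|\nabla u|^2\qquad\text{for all }u\in C^\infty(M_P).
\]
If $\mu$ is the length measure of an invariant conformal metric $g$, then $\sbar(P,\mu)=\sbar(M_P,g)$.

\begin{remark}\label{rem:criterion}
Suppose that the form $\int|\nabla u|^2-\int u^2\,d\mu$ is nonnegative on the kernel of a linear functional on $C^\infty(M_P)$. Then $\sbar(P,\mu)\ge\mu(\partial M_P)$. Indeed, the form is negative on nonzero constants, so the functional does not vanish on them. Hence every function can be moved into the kernel by adding a constant.
\end{remark}

Let us rewrite the problem on $D$. Invariant probability measures on $\partial M_P$ correspond to probability measures on the union of the free sides, and we denote both by the same letter. Let $V_0=H^1(D)$. For $i=1,2,3$, let $V_i\subset H^1(D)$ consist of the functions that vanish on every mirror whose color is not $i$. Restriction to $D$ identifies the $H^1$ functions of parity $i$ on $M_P$ with $V_i$. Different parities are orthogonal for all the forms involved. Therefore $\sbar(P,\mu)\ge4\lambda$ as soon as
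\begin{align}
\lambda\Var_\mu(u)&\le\int_D|\nabla u|^2&&\text{for all continuous }u\in V_0,\label{eq:even}\\
\lambda\int u^2\,d\mu&\le\int_D|\nabla u|^2&&\text{for all continuous }u\in V_1\cup V_2\cup V_3.\label{eq:odd}
\end{align}
Conversely, if $\mu$ is the normalized length measure of $g$, these inequalities hold with $\lambda=\sbar(M_P,g)/4$. In that case, a nonzero $u\in V_i$ gives equality in \eqref{eq:odd} exactly when it extends to a first eigenfunction of parity $i$. Such a function has zero normal derivative along the mirrors of color $i$.

We shall use the following result from \cite[Corollary 1.7 and Remark 1.6]{Vin25}; see also \cite{KKMS24}.

\begin{theorem}\label{thm:conformal}
Let a finite group act conformally on a compact connected surface $(M,[g])$ with boundary. Assume that no point of $\partial M$ is fixed by the whole group. Then the supremum of $\sbar$ over the invariant metrics in $[g]$ is attained by a smooth metric.
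\end{theorem}

\begin{lemma}\label{lem:smoothing}
For every $P$ and $\mu$ there is a smooth invariant conformal metric $g$ on $M_P$ with $\sbar(M_P,g)\ge\sbar(P,\mu)$.
\end{lemma}

\begin{proof}
We may assume that $\mu$ is a probability measure and that $\beta=\sbar(P,\mu)>0$. Fix an invariant conformal metric on $M_P$, and let $\omega$ be its normalized length measure.

We claim that the mean $m(u)=\int u\,d\mu$ is bounded in the $H^1$ norm. Otherwise there are smooth functions $u_j\to0$ in $H^1$ with $m(u_j)=1$. Their variances tend to zero, so $u_j\to1$ in $L^2(\mu)$. For every smooth $f$ we have $fu_j\to0$ in $H^1$, hence $\Var_\mu(f)=\lim\Var_\mu(fu_j)=0$. So $\mu$ is a Dirac mass, which contradicts its invariance. This proves the claim, and it follows that $\|u-m(u)\|_{H^1}\le C\|\nabla u\|_{L^2}$.

Let $\psi_s$ be the flow of a vector field on $M_P$ that restricts to a unit tangent field on $\partial M_P$, and let $\mu_s=(\psi_s)_*\mu$. Then
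\[
\beta\Var_{\mu_s}(u)\le\int|\nabla(u\circ\psi_s)|^2\le(1+C|s|)\int|\nabla u|^2\qquad\text{for }|s|\le1.
\]
The maps $u\mapsto u\circ\psi_s$ form a strongly continuous group on the Hilbert space $H^1$, and hence so do their adjoints. Thus the mean with respect to $\mu_s$ converges to $m$ in the dual norm as $s\to0$, and
\[
\int(u-m(u))^2\,d\mu_s\le(\beta^{-1}+o(1))\int|\nabla u|^2
\]
uniformly in $u$.

Let $\tilde\mu_\eps$ be the average of the $\mu_s$ against an even mollifier supported in $[-\eps,\eps]$. The measure $(1-\eps)\tilde\mu_\eps+\eps\omega$ has a smooth positive density, and it is invariant because the mollifier is even. It satisfies the last inequality as $\eps\to0$. Hence the supremum in Theorem~\ref{thm:conformal} is at least $\beta$.
\end{proof}

\section{The equivariant Steklov spectrum}\label{sec:spectrum}

In this section and the next, $P$ is a polygon of admissible type $w$, and $g$ is a smooth invariant conformal metric on $M=M_P$, with normalized length measure $\mu$. We write the first eigenspace as $E=E_0\oplus E_1\oplus E_2\oplus E_3$ according to parity. The first lemma is a variant of Weinstock's inequality \cite{Wei54}.

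\begin{lemma}\label{lem:upper}
We have $\sbar(M,g)<4\pi$.
\end{lemma}

\begin{proof}
Map $D$ conformally onto the half-disc $\{|z|\le1,\ \im z\ge0\}$, so that $J$ goes to the semicircle and $I$ to the diameter. After composing with $z\mapsto(z+s)/(1+sz)$ for a suitable $s\in(-1,1)$, we have $\int\re z\,d\mu=0$. Since $\im z\in V_3$, we can apply \eqref{eq:even} to $\re z$ and \eqref{eq:odd} to $\im z$. As $|z|=1$ on the support of $\mu$, the sum of the two inequalities is $\sbar(M,g)/4\le\pi$.

Suppose that equality holds. Then $\im z$ gives equality in \eqref{eq:odd}. Its normal derivative vanishes nowhere on the open diameter or on the open semicircle. Therefore, if $\im z\in V_i$ with $i\neq0$, there is no mirror of color $i$. In particular the color $3$ does not occur. But then all mirrors lie in $I$, so $\im z\in V_1\cap V_2$ and no color occurs at all, a contradiction.
\end{proof}

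\begin{lemma}\label{lem:multiplicity}
Each $E_i$ has dimension at most one.
\end{lemma}

\begin{proof}
Let $i\neq0$ and $u\in E_i\setminus\{0\}$. Then $|u|\in V_i$ gives equality in \eqref{eq:odd}, so it is harmonic in the interior of $D$. Hence $u$ has no zeros there, and $\dim E_i\le1$.

Suppose now that $\dim E_0\ge2$. Let $\theta$ be the arclength parameter of $J$, and choose $u\in E_0\setminus\{0\}$ with $\int u\theta\,d\mu=0$. Since also $\int u\,d\mu=0$, there is no $\theta_0\in\R$ for which $(\theta-\theta_0)u$ has a fixed sign on the free sides. Up to replacing $u$ by $-u$, there are thus points $z_1,z_2,z_3$, in this order in the interior of $J$, with $u(z_1)>0$, $u(z_2)<0$ and $u(z_3)>0$.

By Courant's nodal domain theorem, $\{u>0\}$ and $\{u<0\}$ are connected subsets of $M$. They are also $G$-invariant. Removing from $M$ the preimage of the mirrors of colors $1$ and $2$ leaves two disjoint open sets, which are exchanged by $\rho_1$. Hence $\{u<0\}$ meets that preimage, and $u(z_4)<0$ for some $z_4\in I$. Projecting to $D$, we find a path from $z_1$ to $z_3$ on which $u>0$ and a path from $z_2$ to $z_4$ on which $u<0$. The four points lie in cyclic order on $\partial D$, so the two paths meet, which is absurd.
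\end{proof}

\section{Minimal surfaces from first eigenfunctions}\label{sec:eigenmaps}

In this section we scale $g$ so that $\sigma_1=1$. The length of $\partial M$ is then $L=\sbar(M,g)<4\pi$.

\begin{definition}
A \emph{minimal eigenmap} is a weakly conformal map $\Phi=(\Phi_0,\dots,\Phi_3)\colon M\to\R^4$ with $\Phi_i\in E_i$ for all $i$ and $|\Phi|=1$ on $\partial M$.
\end{definition}

\subsection{Embeddedness}

We use the free boundary form of the Li--Yau inequality \cite{LY82,FS11,Vol16}. We include its proof, since branch points must be allowed.

\begin{lemma}\label{lem:embedded}
Every minimal eigenmap is a $G$-equivariant free boundary minimal embedding of $M$ in $B^4$, with area $L/2$. The induced metric has the same Steklov eigenvalues and eigenfunctions as $g$.
\end{lemma}

\begin{proof}
The map $\Phi$ is smooth, equivariant and harmonic, and $\partial_\eta\Phi=\Phi$ on $\partial M$. By the maximum principle, $|\Phi|<1$ in the interior. By weak conformality, the induced metric is conformal to $g$ and agrees with $g$ along $\partial M$. The area is $\frac12\int_M|\nabla\Phi|^2=\frac12\int_{\partial M}|\Phi|^2=L/2$. It remains to prove that $\Phi$ is an injective immersion.

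For $y\in\R^4$, weak conformality gives
\[
\Delta\log|\Phi-y|=\frac{|\nabla\Phi|^2}{|\Phi-y|^2}-\frac{2\,|\langle\nabla\Phi,\Phi-y\rangle|^2}{|\Phi-y|^4}\ge0
\]
away from $\Phi^{-1}(y)$. Now let $y\in B^4$ and consider
\[
F=\log|\Phi-y|+\tfrac12\log\bigl(1-2\langle\Phi,y\rangle+|y|^2|\Phi|^2\bigr).
\]
The second term is zero if $y=0$, and otherwise it differs from $\log\bigl|\Phi-y/|y|^2\bigr|$ by a constant. So, away from $\Phi^{-1}(y)$, the function $F$ is subharmonic and satisfies
\[
\partial_\eta F=\frac{1-\langle\Phi,y\rangle}{|\Phi-y|^2}+\frac{|y|^2-\langle\Phi,y\rangle}{|\Phi-y|^2}=1\qquad\text{on }\partial M.
\]

Near an interior preimage of $y$ we have $\Phi-y=\re(a\zeta^k)+O(|\zeta|^{k+1})$, with $k\ge1$, $a\in\mathbb C^4\setminus\{0\}$ and $\sum a_j^2=0$. The flux of $\nabla F$ out of a small disc around this point tends to $2\pi k$. A boundary preimage occurs only if $|y|=1$. In that case $F=2\log|\Phi-y|$ and $\Phi$ is an immersion at the point, so the flux out of a small half-disc tends to $2\pi$; we set $k=1$. The preimages are isolated, and the divergence theorem gives
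\[
2\pi\sum_{p\in\Phi^{-1}(y)}k(p)\le L<4\pi.
\]
Hence $y$ has at most one preimage, and that preimage is not a branch point.
\end{proof}

\subsection{Variations of the metric}

Let $Q_g(u)=\int_M|\nabla u|^2-\int_{\partial M}u^2$. For a smooth symmetric $2$-tensor $h$, we have $Q_{g+th}=Q_g+tQ'_h+O(t^2)$ as bounded forms on $H^1(M)$, and the length of $\partial M$ for $g+th$ is $L+tL'_h+O(t^2)$. Here
\[
Q'_h(u)=-\int_M\bigl\langle du\otimes du-\tfrac12|\nabla u|^2g,\,h\bigr\rangle-\frac12\int_{\partial M}u^2\,h(\tau,\tau),\qquad L'_h=\frac12\int_{\partial M}h(\tau,\tau).
\]
The next lemma is the separation argument of \cite{Nad96,FS16} with an inhomogeneous term, which will account for the effect of a surgery.

\begin{lemma}\label{lem:separation}
Let $Z\subset M$ be a finite invariant set, let $q$ be a $G$-invariant quadratic form on $E$, and let $m\in\R$. Assume that
\begin{equation}\label{eq:gain}
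\sum_{i=0}^3q(\Phi_i)+m>0\qquad\text{for every minimal eigenmap }\Phi.
\end{equation}
Then there is an invariant tensor $h$, vanishing near $Z$, such that $Q'_h+q$ is positive definite on $E$ and $L'_h+m>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:multiplicity}, each nonzero $E_i$ is spanned by one function $\phi_i$, and invariant forms on $E$ are diagonal in this basis. As $h$ ranges over the invariant tensors vanishing near $Z$, the vectors with entries $(Q'_h+q)(\phi_i)$ and $L'_h+m$ form an affine subspace. If the conclusion fails, this subspace misses the open positive orthant. Hence there are $a_i,a\ge0$, not all zero, such that
\[
\sum_i a_i(Q'_h+q)(\phi_i)+a(L'_h+m)\le0\qquad\text{for all such }h.
\]
Put $\Phi_i=\sqrt{a_i}\,\phi_i$, and $\Phi_i=0$ if $E_i=0$. Taking $h=0$ gives $\sum q(\Phi_i)+am\le0$. Moreover, the part that is linear in $h$ must vanish:
\[
-\int_M\langle S,h\rangle+\frac12\int_{\partial M}(a-|\Phi|^2)\,h(\tau,\tau)=0,\qquad S=\sum_i\bigl(d\Phi_i\otimes d\Phi_i-\tfrac12|\nabla\Phi_i|^2g\bigr).
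\]
Both $S$ and $|\Phi|^2$ are invariant. Testing with $h=fS$, where $f\ge0$ is invariant and vanishes near $Z\cup\partial M$, we get $S=0$. Testing next with $h=f(a-|\Phi|^2)g$, where $f\ge0$ is invariant and vanishes near $Z$, we get $|\Phi|^2=a$ on $\partial M$. If $a=0$, then all $a_i$ vanish too, which is excluded. So we may normalize $a=1$, and then $\Phi$ is a minimal eigenmap that violates \eqref{eq:gain}.
\end{proof}

From now on, $\|\cdot\|$ denotes the norm of $H^1(M)$ and the corresponding norm of quadratic forms.

\begin{lemma}\label{lem:perturbation}
Suppose that $Q'_h+q$ is positive definite on $E$. Let $q_t$ be positive or negative semidefinite forms on $H^1(M)$ such that $q_t\to q$ on $E$ and $t\|q_t\|\to0$ as $t\downarrow0$. Then there is $\kappa>0$ such that, for all small $t>0$,
\[
Q_{g+th}(u)+tq_t(u)\ge\kappa t\|u\|^2\qquad\text{whenever }\int u\,d\mu=0.
\]
\end{lemma}

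\begin{proof}
Write $u=\phi+v$, where $\phi\in E$ and $v$ is orthogonal in $L^2(\mu)$ to $E$ and to the constants. The next Steklov eigenvalue is larger than $1$, so $Q_g(u)=Q_g(v)\ge\kappa_1\|v\|^2$ for some $\kappa_1>0$. Decreasing $\kappa_1$, we also have $t(Q'_h+q_t)(\phi)\ge\kappa_1t\|\phi\|^2$ for small $t$. By the Cauchy--Schwarz inequality for $\pm q_t$, the remaining terms are bounded by
\[
Ct\|v\|(\|\phi\|+\|v\|)+Ct^2\|u\|^2+2t|q_t(\phi)|^{1/2}|q_t(v)|^{1/2}+t|q_t(v)|=o(1)\bigl(t\|\phi\|^2+\|v\|^2\bigr).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:eigenmap}
If $\sbar(M,g)=\Lambda(w)$, then a minimal eigenmap exists.
\end{corollary}

\begin{proof}
Otherwise \eqref{eq:gain} holds vacuously with $q=0$ and $m=0$. Let $h$ be given by Lemma~\ref{lem:separation}. By Lemma~\ref{lem:perturbation} with $q_t=0$ and Remark~\ref{rem:criterion}, we get $\sbar(M,g+th)\ge L+tL'_h+O(t^2)>\Lambda(w)$ for small $t>0$, a contradiction.
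\end{proof}

\section{Degeneration analysis}\label{sec:degeneration}

In this section we study a maximizing sequence. Because the quotient is a disc, we can use its M\"obius group to prevent the boundary measures from concentrating.

\begin{proposition}\label{prop:compactness}
Let $w$ be admissible. There are a word $v\preceq w$, a polygon $P$ of type $v$ and a smooth invariant metric $g$ on $M_P$ such that $\sbar(M_P,g)\ge\Lambda(w)$.
\end{proposition}

\begin{proof}
Let $\lambda=\Lambda(w)/4$, which lies in $(0,\pi]$ by Lemma~\ref{lem:upper}. Take a maximizing sequence of polygons $P_j$ and invariant conformal metrics, with normalized length measures $\mu_j$ on $\partial D$. They satisfy \eqref{eq:even} and \eqref{eq:odd} with constants $\lambda_j\to\lambda$. The $\mu_j$ have no atoms. By Hersch's balancing lemma \cite{Her70}, we may apply conformal automorphisms of $D$ and assume $\int z\,d\mu_j=0$.

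Along a subsequence, $\mu_j$ converges weakly to a probability measure $\mu$ with $\int z\,d\mu=0$, each vertex converges, and each side converges to a closed connected subset of $\partial D$. Let $Z$ be the finite set of limits of vertices. We say that a side \emph{survives} if its limit is not a point.

Inequality \eqref{eq:even} passes to the limit. Suppose that $\mu$ has an atom of mass $\alpha>0$. Apply \eqref{eq:even} to logarithmic cutoff functions that equal $1$ at the atom, whose supports shrink to it and whose energies tend to zero. This gives $\alpha-\alpha^2=0$. So $\mu$ is a Dirac mass on $\partial D$, which contradicts $\int z\,d\mu=0$. Therefore $\mu$ has no atoms. In particular, it is carried by the limits of the surviving free sides, and at least one free side survives.

Next fix $i\in\{1,2,3\}$. Let $u\in H^1(D)$ be continuous and vanish on the limits of the surviving mirrors whose color is not $i$. Choose Lipschitz functions $0\le f_k\le1$ that vanish near $Z$, converge to $1$ pointwise outside $Z$, and have energies tending to zero. For fixed $k$ and large $j$, the function $f_ku$ lies in the space $V_i$ of $P_j$. Letting $j\to\infty$, we obtain
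\[
\lambda\int(f_ku)^2\,d\mu\le\int_D|\nabla(f_ku)|^2.
\]
Since $u$ is bounded and $\mu(Z)=0$, letting $k\to\infty$ proves \eqref{eq:odd} for $u$.

The function $u\equiv1$ violates \eqref{eq:odd}. Hence, for every $i$, some mirror of a color other than $i$ survives, which means that at least two colors survive. Discard the collapsed sides and merge adjacent sides with equal labels. We obtain a polygon $P$ whose type is a word $v\preceq w$, and we have shown that $\sbar(P,\mu)\ge4\lambda$. Lemma~\ref{lem:smoothing} concludes the proof.
\end{proof}

\section{Surgery procedure}\label{sec:surgery}

Let $P$ be a polygon of type $v$, let $p\in\partial D$, and let $\ell$ be a letter different from the labels of the sides that contain $p$. Cut off a small neighborhood $\{|\zeta|<\eps\}$ of $p$ in a standard chart, and give the label $\ell$ to the new circular side. We say that the type of the resulting polygon is obtained from $v$ by an \emph{insertion}. If $p$ is a vertex, a pair of consecutive letters $(a,a')$ becomes $(a,\ell,a')$. Otherwise a letter $a$ becomes $(a,\ell,a)$.

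\begin{lemma}\label{lem:insertion}
If $v\preceq w$ and $v\neq w$, then some word $v'\preceq w$ is obtained from $v$ by an insertion.
\end{lemma}

\begin{proof}
There are consecutive letters $a\neq a'$ of $v$ between which a nonempty block of $w$ was deleted. If this block contains a letter $\ell\notin\{a,a'\}$, insert $\ell$ between $a$ and $a'$. Otherwise the block begins with $a'$ and ends with $a$, and we replace $a$ by $(a,a',a)$.
\end{proof}

\begin{proposition}\label{prop:surgery}
Let $P$ be a polygon of admissible type $v$, and let $v'$ be obtained from $v$ by an insertion. Then $\Lambda(v')>\sbar(M_P,g)$ for every smooth invariant metric $g$ on $M_P$.
\end{proposition}

We first record an estimate on the annulus $A=\{\eps<|\zeta|<r\}$, where $T=\log(r/\eps)\ge1$. Let $u\in H^1(A)$, and let $c_k$ and $c'_k$, $k\in\mathbb Z$, be its Fourier coefficients on the outer and on the inner circle. Minimizing the energy of each mode gives
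\begin{equation}\label{eq:annulus}
\int_A|\nabla u|^2\ge\frac{2\pi}{T}(c_0-c'_0)^2+2\pi\sum_{k\neq0}|k|\,e_k,
\end{equation}
where $e_k=(|c_k|^2+|c'_k|^2)\coth(|k|T)-2|c_k||c'_k|/\sinh(|k|T)$. With a universal constant $C$, we have
\begin{align}
e_k&\ge(1-Ce^{-2|k|T})|c_k|^2+\tfrac12|c'_k|^2,\label{eq:loss}\\
e_k&\ge(1+2e^{-2|k|T})|c_k|^2\qquad\text{if }c'_k=0.\label{eq:dirichlet}
\end{align}
For comparison, the harmonic function on $\{|\zeta|<r\}$ that agrees with $u$ on the outer circle has energy $2\pi\sum|k||c_k|^2$. On a half-annulus we use the same formulas after even reflection, with all energies halved.

\begin{proof}[Proof of Proposition~\ref{prop:surgery}]
Write $M=M_P$. We may assume that $g$ is conformal and that $\sigma_1=1$, and we use the notation of Section~\ref{sec:eigenmaps}. Let $p$ and $\ell$ define the insertion, and let $Z$ be the orbit of $p$. Transport a standard chart at $p$ to the other points of $Z$, and let $U_r$ be the invariant set where $|\zeta|<r$. It consists of disjoint discs or half-discs.

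The new surface is obtained from $M\setminus U_\eps$ as follows. If $\ell=0$, the circles $\{|\zeta|=\eps\}$ become boundary components. If $\ell\neq0$, each point $z$ with $|\zeta|=\eps$ is identified with $\rho_\ell z$.

\medskip\noindent\textbf{Step 1: choice of the metric.}
We distinguish three cases, and in each we define an invariant form $q$ on $E$ and a number $m$.
\begin{enumerate}[label=(\alph*)]
\item \emph{Holes: $\ell=0$.} Here $p$ is an interior point of $M$. We set $q(\phi)=-\sum_{z\in Z}\phi(z)^2$ and $m=|Z|$.
\item \emph{Handles or strips: $\ell\neq0$ and $\rho_\ell p\neq p$.} We write $u^\pm=(u\pm u\circ\rho_\ell)/2$, and we set $q(\phi)=\pi\sum_{z\in Z}\phi^-(z)^2$ and $m=0$.
\item \emph{Cross-cap: $\ell\neq0$ and $\rho_\ell p=p$.} Here $p$ is a vertex between mirrors of the other two colors. Hence $Z=\{p\}$ lies in the interior of $M$, and $\rho_\ell$ acts as $\zeta\mapsto-\zeta$. We set $q(\phi)=2\pi|\nabla\phi(p)|^2$, with the gradient computed in the chart, and $m=0$.
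\end{enumerate}
For a minimal eigenmap $\Phi$, the quantity $\sum q(\Phi_i)+m$ equals, respectively,
\[
|Z|\,(1-|\Phi(p)|^2),\qquad\frac{\pi|Z|}{4}\,|\Phi(p)-\Phi(\rho_\ell p)|^2,\qquad2\pi|\nabla\Phi(p)|^2.
\]
All three are positive, because $\Phi$ is a proper embedding by Lemma~\ref{lem:embedded}. So Lemma~\ref{lem:separation} provides a tensor $h$. We fix $r_0>0$ such that $h=0$ on $U_{r_0}$.

\medskip\noindent\textbf{Step 2: the competitor.}
For small $t>0$, we choose the radii according to the three cases:
\[
\text{(a) } r=r_0,\ \eps=t;\qquad\text{(b) } r=t^2,\ \eps=re^{-1/t};\qquad\text{(c) } r=r_0,\ \eps=\sqrt t.
\]
Let $P_t$ be the polygon of type $v'$ given by $D\setminus U_\eps$ with the conformal structure of $g+th$. Let $\mu_t$ be the length measure of $g+th$ on $\partial M\setminus U_r$. In case (a) we add a uniformly distributed mass $t$ on each new circle. In all cases $\mu_t$ is invariant, and for small $t$ its total mass is
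\begin{equation}\label{eq:mass}
L+t(L'_h+m)+O(t^2)>L.
\end{equation}

Given $u\in C^\infty(M_{P_t})$, let $\hat u\in H^1(M)$ agree with $u$ outside $U_r$ and be harmonic in $U_r$, with Neumann condition on $U_r\cap\partial M$. We claim that
\begin{equation}\label{eq:comparison}
\int_{M_{P_t}}|\nabla u|^2-\int u^2\,d\mu_t\ge Q_{g+th}(\hat u)+tq_t(\hat u)-o(t)\|\hat u\|^2,
\end{equation}
uniformly in $u$, for some forms $q_t$ as in Lemma~\ref{lem:perturbation}.

Assume this for a moment. By Lemma~\ref{lem:perturbation}, for small $t$ the left-hand side is nonnegative whenever $\int\hat u\,d\mu=0$. Remark~\ref{rem:criterion} and \eqref{eq:mass} then give $\sbar(P_t,\mu_t)>L$, and Lemma~\ref{lem:smoothing} gives $\Lambda(v')>L$, as desired.

\medskip\noindent\textbf{Step 3: proof of \eqref{eq:comparison}.}
The two sides have the same Dirichlet and boundary terms outside $U_r$, and the boundary term of $Q_{g+th}(\hat u)$ inside $U_r$ has a favorable sign. So we only need to compare the remaining terms in $U_r$, by means of \eqref{eq:annulus}.

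\emph{Case (a).} On each annulus we must subtract $t\sum_k|c'_k|^2$ from the energy. For $k\neq0$ this is absorbed by the last term of \eqref{eq:loss}, and the loss in \eqref{eq:loss} is $O(t^2)\|\hat u\|^2$. For $k=0$, since $tT\to0$, we have
\[
\frac{2\pi}{T}(c_0-c'_0)^2-t(c'_0)^2\ge-\frac{t}{1-tT/(2\pi)}\,c_0^2=-(t+o(t))\,c_0^2.
\]
Thus \eqref{eq:comparison} holds with $q_t=-\sum c_0^2$, summed over the components of $U_{r_0}$. This form is bounded and independent of $t$, and it equals $q$ on $E$ by the mean value property.

\emph{Case (b).} The energies of $u$ and of $\hat u$ in $U_r$ split into those of their even and odd parts under $\rho_\ell$. By the gluing rule, $u^-$ vanishes where $|\zeta|=\eps$. Apply \eqref{eq:annulus} and \eqref{eq:loss} to $u^+$ and to $u^-$, with $T=1/t$. The modes $k\neq0$ lose $O(e^{-2/t})\|\hat u\|^2$. The zero mode of $u^-$ gains at least $tq_t(\hat u)$, where $q_t(\hat u)$ is $\pi$ times the sum of the squared means of $\hat u^-$ over the circles or semicircles $\{|\zeta|=t^2\}$. Clearly $q_t\to q$ on $E$. Comparing these means with the ones at radius $r_0$, by the first term of \eqref{eq:annulus}, we find $\|q_t\|\le C\log(1/t)$. Hence $t\|q_t\|\to0$.

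\emph{Case (c).} On the inner circle $u(-\zeta)=u(\zeta)$, so $c'_{\pm1}=0$. Since $e^{-2T}=t/r_0^2$, by \eqref{eq:dirichlet} the modes $k=\pm1$ gain at least
\[
\frac{4\pi t}{r_0^2}\bigl(|c_1|^2+|c_{-1}|^2\bigr)=:tq_t(\hat u).
\]
The form $q_t$ is bounded and independent of $t$, and it equals $2\pi|\nabla\phi(p)|^2$ on harmonic functions $\phi$. By \eqref{eq:loss}, the modes $|k|\ge2$ lose only $O(t^2)\|\hat u\|^2$. The zero mode contributes a nonnegative term. This proves \eqref{eq:comparison} in the last case.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Existence of a maximizer}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda^*$ be the largest of the finitely many numbers $\Lambda(v)$ with $v\preceq w$, and let $v_0\preceq w$ be any word with $\Lambda(v_0)=\Lambda^*$. Proposition~\ref{prop:compactness} gives a polygon $P$ of type $v\preceq v_0$ and a metric $g$ with $\sbar(M_P,g)\ge\Lambda^*$.

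If $v\neq w$, then Lemma~\ref{lem:insertion} and Proposition~\ref{prop:surgery} yield a word $v'\preceq w$ with $\Lambda(v')>\Lambda^*$, which is impossible. So $v=v_0=w$. This shows both that $w$ is the only word at which $\Lambda^*$ is attained and that $\sbar(M_P,g)=\Lambda(w)$. The remaining assertions follow from Lemma~\ref{lem:upper}, Corollary~\ref{cor:eigenmap} and Lemma~\ref{lem:embedded}.
\end{proof}

\subsection{Controlling the topology}

Given $c,b\ge1$, consider the admissible words
\begin{equation}\label{eq:words}
w=(\underbrace{0,3,0,3,\dots}_{b+1\text{ letters}},\ i_1,\dots,i_{c+1}),\qquad i_j\in\{1,2,3\},\quad i_1=1,\quad i_2=2,\quad i_{c+1}\neq3.
\end{equation}
We denote by $w_{c,b}$ the one whose second block is $(1,2,1,2,\dots)$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $w$ be any word as in \eqref{eq:words}, and let $\Phi\colon M_P\to B^4$ be given by Theorem~\ref{thm:main}. Its area is $\Lambda(w)/2<2\pi$.

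By Lemma~\ref{lem:topology}, $M_P$ is nonorientable and $\chi(M_P)=2-c-b$. Every free side has one or two neighbors of color $3$, and it gives one or two boundary components accordingly. So the number of boundary components equals the number of vertices between a letter $0$ and a letter $3$, which is $b$. Hence $M_P$ is diffeomorphic to $N_{c,b}$.

No component of $\Phi$ vanishes identically, since $N_{c,b}$ does not embed properly in $B^3$. By Lemma~\ref{lem:multiplicity}, the four components form a basis of the first eigenspace. We let $\Sigma_{c,b}$ be the surface obtained from $w_{c,b}$.
\end{proof}

\begin{remark}
The same argument recovers the orientable realization theorem of \cite{KKMS24}. Use the second block $(1,3,1,\dots,3,1)$ with $2k+1$ letters; then $M_P$ is orientable, with genus $k$ and $b$ boundary components. Now $V_2\subset V_1$, so a nonzero element of $E_2$ would have vanishing Dirichlet and Neumann data on a mirror of color $1$, which is impossible. Hence the surface lies in the three-dimensional ball $B^4\cap\{x_2=0\}$.
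\end{remark}

\subsection{Counting the surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume $c\ge2$. There are two choices for each of $i_3,\dots,i_c$ in \eqref{eq:words} and at least one for $i_{c+1}$, hence at least $2^{c-2}$ possible second blocks. The second block can be read off from the cyclic word, as the shortest block that contains every $1$ and $2$ and no $0$. So we have at least $2^{c-3}$ words that are distinct up to reversal. By the proof of Theorem~\ref{thm:A}, each gives a surface $\Sigma_w$ with the required properties. It suffices to bound, by a universal constant, the number of these words for which $\Sigma_w$ is congruent to a given surface $\Sigma$.

Let $\Gamma\subset O(4)$ be the symmetry group of $\Sigma$. It acts faithfully on $\Sigma$, because $\Sigma$ spans $\R^4$, and it is therefore finite, because $\chi(\Sigma)<0$. A congruence from $\Sigma_w$ to $\Sigma$ induces a homomorphism $G\to\Gamma$. If two words induce conjugate homomorphisms, their surfaces are equivariantly homeomorphic. The quotient disc and the stabilizers of its points then show that the words agree up to reversal. So we need to count conjugacy classes of homomorphisms $G\to\Gamma$.

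By Jordan's theorem, $\Gamma$ has a normal abelian subgroup $A$ whose index is at most a universal constant $K$. Being diagonalizable over $\mathbb C$, the group $A$ is generated by four elements. There are at most $K^2$ homomorphisms $G\to\Gamma/A$. The lifts of each to $\Gamma$, if any exist, are classified up to conjugation by $A$ by the cohomology group $H^1(G,A)$. This group is a subquotient of $A\times A$ and is annihilated by $|G|=4$, so it has at most $4^8$ elements. There are thus at most $4^8K^2$ conjugacy classes, and we can take $\delta=(8\cdot4^8K^2)^{-1}$.
\end{proof}

\section{Asymptotic behavior}\label{sec:asymptotic}

In this last section we prove Proposition~\ref{prop:C}. The convergence of the areas holds for all admissible words.

\begin{lemma}\label{lem:limit}
Among admissible words, $\Lambda(w)\to4\pi$ as the length of $w$ tends to infinity.
\end{lemma}

\begin{proof}
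Fix $k\ge1$. If $w$ is long enough, one of its two blocks contains $k$ disjoint copies of the same pair of consecutive letters. Hence $v_k\preceq w$ for a word $v_k$ of one of the forms
\[
(0,\,i,j,\dots,i,j)\quad\text{with colors }i\neq j,\qquad\text{or}\qquad(0,3,\dots,0,3,\,i)\quad\text{with }i\in\{1,2\},
\]
in which the pair is repeated $k$ times. By Theorem~\ref{thm:main}, it is enough to show that $\liminf\Lambda(v_k)\ge4\pi$ for each of these finitely many patterns.

We realize $v_k$ on the unit half-disc. For the first form, the semicircle is the free side and the diameter is divided into $2k$ equal mirrors. For the second form, the diameter has color $i$ and the semicircle is divided into $2k$ equal sides. Let $\mu_k$ be the normalized arclength on the free sides. The densities of the $\mu_k$ converge weakly-$*$ in $L^\infty$ to the density of $\mu=d\theta/\pi$ on the semicircle.

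We claim that, for every $\lambda<\pi$, inequalities \eqref{eq:even} and \eqref{eq:odd} hold for large $k$. Otherwise, along a subsequence, there are functions $u_k$ of a fixed parity with $\int u_k^2\,d\mu_k=1$ and energy at most $\lambda$, and with $\int u_k\,d\mu_k=0$ if the parity is $0$. They are bounded in $H^1$. A subsequence converges weakly to some $u$, and the traces converge strongly in $L^2$. So $\int u^2\,d\mu=1$ and $u$ has energy at most $\lambda$.

If the parity is $0$, then $\int u\,d\mu=0$. If it is not $0$, then the $u_k$ vanish on the whole diameter, on every other side of the diameter, or on every other side of the semicircle. In the last case $u$ would vanish on the semicircle, which is impossible. So $u$ vanishes on the diameter. In either situation, the even or odd extension of $u$ to the unit disc has zero mean on the circle. The unit disc has $\sigma_1=1$, so the energy of $u$ is at least $\int_0^\pi u^2\,d\theta=\pi>\lambda$. This contradiction proves the claim, and Lemma~\ref{lem:smoothing} completes the proof.
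\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C}]
The area of $\Sigma_{c,b}$ is $\Lambda(w_{c,b})/2$. Since $w_{c,b}\preceq w_{c+1,b}$ and $w_{c,b}\preceq w_{c,b+1}$, strict monotonicity follows from Theorem~\ref{thm:main}. The word $w_{c,b}$ has $c+b+2$ letters, so the limit is given by Lemma~\ref{lem:limit}.
\end{proof}

\begin{thebibliography}{KKMS26}

\bibitem[CFS22]{CFS22} A. Carlotto, G. Franz and M. B. Schulz, \emph{Free boundary minimal surfaces with connected boundary and arbitrary genus}, Camb. J. Math. \textbf{10} (2022), 835--857.

\bibitem[DJ91]{DJ91} M. W. Davis and T. Januszkiewicz, \emph{Convex polytopes, Coxeter orbifolds and torus actions}, Duke Math. J. \textbf{62} (1991), 417--451.

\bibitem[FPZ17]{FPZ17} A. Folha, F. Pacard and T. Zolotareva, \emph{Free boundary minimal surfaces in the unit 3-ball}, Manuscripta Math. \textbf{154} (2017), 359--409.

\bibitem[Fra22]{Fra22} G. Franz, \emph{Contributions to the theory of free boundary minimal surfaces}, Ph.D. thesis, ETH Zurich, 2022, arXiv:2208.12188.

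\bibitem[FL14]{FL14} A. Fraser and M. M. Li, \emph{Compactness of the space of embedded minimal surfaces with free boundary in three-manifolds with nonnegative Ricci curvature and convex boundary}, J. Differential Geom. \textbf{96} (2014), 183--200.

\bibitem[FSa21]{FSa21} A. Fraser and P. Sargent, \emph{Existence and classification of $S^1$-invariant free boundary annuli and M\"obius bands in $\mathbb B^n$}, J. Geom. Anal. \textbf{31} (2021), arXiv:1910.03238.

\bibitem[FS11]{FS11} A. Fraser and R. Schoen, \emph{The first Steklov eigenvalue, conformal geometry, and minimal surfaces}, Adv. Math. \textbf{226} (2011), 4011--4030.

\bibitem[FS16]{FS16} A. Fraser and R. Schoen, \emph{Sharp eigenvalue bounds and minimal surfaces in the ball}, Invent. Math. \textbf{203} (2016), 823--890.

\bibitem[Her70]{Her70} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

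\bibitem[KL21]{KL21} N. Kapouleas and M. M. Li, \emph{Free boundary minimal surfaces in the unit three-ball via desingularization of the critical catenoid and the equatorial disc}, J. Reine Angew. Math. \textbf{776} (2021), 201--254.

\bibitem[KKMS24]{KKMS24} M. Karpukhin, R. Kusner, P. McGrath and D. Stern, \emph{Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization}, arXiv:2402.13121.

\bibitem[KKMS26]{KKMS26} M. Karpukhin, R. Kusner, P. McGrath and D. Stern, \emph{Nonorientable minimal surfaces embedded in the round 4-sphere}, arXiv:2608.23890.

\bibitem[KPS25]{KPS25} M. Karpukhin, R. Petrides and D. Stern, \emph{Existence of metrics maximizing the first Laplace eigenvalue on closed surfaces}, arXiv:2505.05293.

\bibitem[Law70]{Law70} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. (2) \textbf{92} (1970), 335--374.

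\bibitem[LY82]{LY82} P. Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem[MP20]{MP20} H. Matthiesen and R. Petrides, \emph{Free boundary minimal surfaces of any topological type in Euclidean balls via shape optimization}, arXiv:2004.06051.

\bibitem[Nad96]{Nad96} N. Nadirashvili, \emph{Berger's isoperimetric problem and minimal immersions of surfaces}, Geom. Funct. Anal. \textbf{6} (1996), 877--897.

\bibitem[Pet24]{Pet24} R. Petrides, \emph{Geometric spectral optimization on surfaces}, arXiv:2410.13347.

\bibitem[Vin25]{Vin25} D. Vinokurov, \emph{Conformal optimization of eigenvalues on surfaces with symmetries}, arXiv:2502.03756.

\bibitem[Vol16]{Vol16} A. Volkmann, \emph{A monotonicity formula for free boundary surfaces with respect to the unit ball}, Comm. Anal. Geom. \textbf{24} (2016), 195--221.

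\bibitem[Wei54]{Wei54} R. Weinstock, \emph{Inequalities for a classical eigenvalue problem}, J. Rational Mech. Anal. \textbf{3} (1954), 745--753.

\end{thebibliography}

\end{document}
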